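# A Sharp Threshold for Estimation in Partially Observed Ising Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe $M$ sites of an Ising model whose other sites are hidden, arbitrarily numerous and connected by an unknown graph. We determine when the conditional probabilities and the law of the observed field can be estimated. If the hidden sites are below the tree uniqueness threshold, conditional probabilities can be estimated from $n$ samples with squared error $O(\sqrt{\log(Mn)/n})$. In high dimension this is the minimax rate of models with no hidden site. Polynomial rates persist at the threshold itself. Above it, $e^{\Omega(M)}$ samples are necessary. The transition is at $r=1$ for models with total interaction at most $r$ per site, and at $(d-1)\tanh\beta=1$ for models of degree $d$ with couplings at most $\beta$. The upper bounds are oracle inequalities, and they also give estimators of the interaction neighborhoods. For fixed accuracy, we give a polynomial-time procedure up to the threshold. We show that none exists for $r>1$ if one-way functions exist.

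## 1. Introduction

Ising models are a standard description of interacting binary units, such as the neurons of a population. A recording covers only a small part of such a system. The unrecorded units interact with each other and with the recorded ones, so the observed field has interactions of every order and every range. The statistician knows neither the number of hidden units nor their connections.

Let $V$ be the set of $M$ observed sites, and let $P$ be the law of the spins in $V$. Given $n$ independent samples from $P$, we consider two problems.

**Conditional probability problem (CP).** Estimate the law of an observed spin given the other observed spins, and find the sites on which it depends.

**Observed law problem (OL).** Estimate $P$ in total variation.

Lerasle and Takahashi [19] made partial observation the center of an oracle approach to CP, with no restriction on temperature or range. Their risk bound has a variance term exponential in the size of the selected neighborhood, so it is informative when about $\log n$ sites carry most of the interaction. Later work showed that, when all sites are observed, $O(\log M)$ samples suffice for CP at any fixed accuracy and temperature [7, 17, 27].

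With hidden sites, the known results need additional structure or use a weaker loss. They assume tree-like graphs [2], ferromagnetic couplings with bounded Markov blankets [8], or hidden sites that do not interact [12]. Moitra, Mossel and Sandon [22] allow arbitrary hidden sites at high temperature, and learn $P$ up to $o(M)$ in transportation distance. On the negative side, hidden sites can encode circuits and noisy parities [5, 8, 22].

Our first goal is to locate the exact limit of both problems. Let $\kappa=r$ for the class of models with total interaction at most $r$ per site, so that $1/\kappa$ is the temperature parameter of [19]. Let $\kappa=(d-1)\tanh\beta$ for the class of models of degree $d\ge3$ with couplings at most $\beta$. We prove the following bounds on the number of samples needed for a small error $\varepsilon$, uniformly in the number of hidden sites.

| | $\kappa<1$ | $\kappa=1$ | $\kappa>1$ |
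|---|---|---|---|
| CP, squared error $\varepsilon$ | $O(\varepsilon^{-2}\log\frac M\varepsilon)$ | $O(\varepsilon^{-6}\log\frac M\varepsilon)$ | $e^{\Omega(M)}$ |
| OL, total variation $\varepsilon$ | $O(M^2\varepsilon^{-4}\log\frac M\varepsilon)$ | $O(M^6\varepsilon^{-12}\log\frac M\varepsilon)$ | $e^{\Omega(M)}$ |

Thus the sample complexity of CP jumps from $\log M$ to $e^{\Omega(M)}$ at $\kappa=1$. The upper bounds need high temperature only among the hidden sites. Couplings that involve an observed site may have any fixed total strength.

Our second goal is computational. For $\kappa<1$ we solve CP in time $M^{O(\log(1/\varepsilon))}$, and OL in quasi-polynomial time with polynomially many samples.

Section 2 fixes the notation. Section 3 gives the oracle inequalities, Section 4 treats low temperature, and Section 5 presents the algorithm. Section 6 compares our results with earlier work. The proofs are in Section 7, and the classical tools they use are stated in Section 8.

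## 2. Notations and Main Assumptions

An Ising model on a finite set $G$ is a law on $\{-1,1\}^G$ of the form
$$\mu(\sigma)\propto\exp\Big(\sum_{\{u,v\}}J_{uv}\sigma_u\sigma_v+\sum_u h_u\sigma_u\Big),$$
with $J$ symmetric and $J_{uu}=0$. We fix the set $V\subset G$ of *observed sites*, with $|V|=M\ge2$, and call $H=G\setminus V$ the set of *hidden sites*. The *observed law* $P$ is the law of $X=(\sigma_j)_{j\in V}$. The data $X^1,\dots,X^n$, with $n\ge2$, are i.i.d. with law $P$, and $P_n$ is their empirical measure.

The conditional probabilities at $i\in V$ are determined by
$$f_i^P(x)=\mathbb E_P\,[X_i\mid X_j=x_j,\ j\in V\setminus\{i\}].$$
An estimator of $f_i^P$ is a function of $(x_j)_{j\ne i}$. Its error is measured by $\|g\|_P^2=\mathbb E_P\,g(X)^2$. We write $\mathrm{KL}$ for the Kullback–Leibler divergence and $\mathrm{TV}$ for the total variation distance.

The *width* of a model is $\max_u(|h_u|+\sum_v|J_{uv}|)$. The *branching number* of $A\subset G$ is
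$$\rho(A)=\max_{u,v\in A,\ J_{uv}\ne0}\ \sum_{w\in A\setminus\{u\}}\tanh|J_{vw}|,$$
with $\rho(A)=0$ if there is no such pair. Our upper bounds use two assumptions.

**W($\lambda$):** *The width is at most $\lambda$.*

**B($\rho$):** *The hidden sites satisfy $\rho(H)\le\rho$.*

Let $\mathcal P(\lambda,\rho)$ be the closure of the set of observed laws of such models, over all finite $G\supset V$. Two standard classes are defined in the same way:

- $\mathcal D(r)$ comes from the models of width at most $r$, and we set $\kappa=r$.
- $\mathcal B(d,\beta)$ comes from the models of maximum degree $d\ge3$ with $|J_{uv}|\le\beta$ and $|h_u|\le\beta$, and we set $\kappa=(d-1)\tanh\beta$.

Each of these is contained in $\mathcal P(\lambda,\kappa)$, with $\lambda=r$ and $\lambda=(d+1)\beta$ respectively.

**Remarks.**

- Changing one spin changes $P(x)$ by a factor at most $e^{2\lambda}$. So these classes are compact sets of positive laws. Our risks are continuous in $P$, so lower bounds over a closure also hold over finite models.
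- The closure contains the observed law of every extremal Gibbs measure on a countable $G$ with the same bounds. Such a measure is a limit of finite-volume measures [11, Theorem 7.12], and boundary conditions do not increase the width.

For $0\le\rho\le1$ we set
$$\delta_n=\sqrt{\frac{\log(Mn)}n},\qquad v_n=\min\Big\{\frac{\delta_n}{1-\rho},\ \delta_n^{1/3}\Big\}.$$
Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $\lambda$.

## 3. General results

### 3.1. Control of the variance term

Let $\zeta_1,\dots,\zeta_n$ be independent fair signs. The Rademacher complexity of a class $\mathcal G$ of functions on $\{-1,1\}^V$ is
$$R_n(\mathcal G)=\max_{x^1,\dots,x^n}\ \mathbb E\sup_{g\in\mathcal G}\frac1n\sum_{k=1}^n\zeta_kg(x^k).$$

**Theorem 3.1.** *For all $\lambda>0$ and $\rho\le1$,*
$$R_n\big(\{\operatorname{artanh}f_i^Q:\ Q\in\mathcal P(\lambda,\rho),\ i\in V\}\big)\le Cv_n .$$

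**Remark.** The key idea is that $\operatorname{artanh}f_i^Q$ is computed exactly by a neural network, of unbounded depth and size, indexed by self-avoiding walks through $H$. The activations are 1-Lipschitz, and the weights passed from one deep layer to the next have total mass at most $\rho$. Hence the complexity does not grow with depth when $\rho<1$.

### 3.2. Oracle inequalities

Let $\hat f_i$ minimize $\sum_k(X_i^k-g(X^k))^2$ over $g\in\{f_i^Q:Q\in\mathcal P(\lambda,\rho)\}$. Let $\hat P$ maximize the likelihood over $\mathcal P(\lambda,\rho)$.

**Theorem 3.2.** *Let $\rho\le1$, and let $P$ be any law on $\{-1,1\}^V$. Each of the following holds with probability at least $1-1/n$:*
$$\|\hat f_i-f_i^P\|_P^2\le\inf_{Q\in\mathcal P(\lambda,\rho)}\|f_i^Q-f_i^P\|_P^2+Cv_n\quad\text{for all }i\in V,\tag{3.1}$$
$$\mathrm{KL}(P\,\|\,\hat P)\le\inf_{Q\in\mathcal P(\lambda,\rho)}\mathrm{KL}(P\,\|\,Q)+CMv_n.\tag{3.2}$$

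**Remarks.**

- If $P\in\mathcal P(\lambda,\rho)$, both bias terms vanish. With Pinsker's inequality, this gives the first two columns of the table in Section 1.
- The bounds do not depend on the number of hidden sites, the degrees, the signs of the couplings or the range of the interactions.

For $\rho<1$, the rate in (3.1) cannot be improved in high dimension.

**Proposition 3.3.** *There is an absolute constant $n_0$ such that the following holds for $n_0\le n\le M\le e^n$. For every estimator $\hat f$, there is a model of width at most $\lambda$, with no hidden site, for which*
$$\mathbb E\|\hat f-f_i^P\|_P^2\ge c\sqrt{(\log M)/n}.$$

**Remark.** In this range, subcritical hidden sites change the minimax risk only by a constant factor. The proof also shows that the minimax risk in the supremum norm stays bounded away from zero. This is why we use $\|\cdot\|_P$ rather than the $L_\infty$ loss of [19].

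### 3.3. Estimation of the interaction neighborhoods

Let $x^{\oplus j}$ be $x$ with the spin at $j$ reversed. Define
$$\omega_{ij}^2=\mathbb E_P\big(f_i^P(X)-f_i^P(X^{\oplus j})\big)^2.$$
The interaction neighborhood of $i$ in the observed field is $\{j:\omega_{ij}>0\}$. Let $\hat\omega_{ij}^2$ be the mean of $(\hat f_i(X)-\hat f_i(X^{\oplus j}))^2$ over a second, independent sample of size $n$.

**Corollary 3.4.** *Let $\rho\le1$ and $P\in\mathcal P(\lambda,\rho)$. With probability at least $1-2/n$, for all $i\in V$,*
$$\{j:\omega_{ij}>2C\sqrt{v_n}\}\subset\{j:\hat\omega_{ij}>C\sqrt{v_n}\}\subset\{j:\omega_{ij}>0\}.$$

## 4. Ising models at low temperature

In this section $\mathcal C$ is $\mathcal D(r)$ or $\mathcal B(d,\beta)$, with $\kappa>1$. Such a class contains a noisy version of every law.

**Theorem 4.1.** *There is $\tau>0$, depending only on $r$ or on $(d,\beta)$, with the following property. Let $M$ be arbitrary, and let $S$ have any law on $\{-1,1\}^V$. Let $(\xi_j)_{j\in V}$ be i.i.d. signs of mean $\tau$, independent of $S$. Then the law of $(S_j\xi_j)_{j\in V}$ belongs to $\mathcal C$.*

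**Theorem 4.2.** *For $M$ large enough, $n\le e^{\tau^2M/20}$, and all estimators $\hat f$ and $\hat P$,*
$$\sup_{P\in\mathcal C}\mathbb E\|\hat f-f_i^P\|_P^2\ge\frac{\tau^2}2,\qquad\sup_{P\in\mathcal C}\mathbb E\,\mathrm{TV}(\hat P,P)\ge\frac\tau4 .$$

**Remark.** We have $\mathcal D(\min\{\lambda,\rho\})\subset\mathcal P(\lambda,\rho)$. So for every $\lambda>1$, the hypothesis $\rho\le1$ of Theorem 3.2 is exactly the right one.

The models behind Theorem 4.2 have very many hidden sites. With polynomially many, a computational obstruction remains.

**Theorem 4.3.** *Let $r>1$, and assume that there are one-way functions secure against polynomial-size circuits. There are a constant $c_r>0$ and a sequence of models of width at most $r$, with $M\to\infty$ and $|G|$ polynomial in $M$, such that every polynomial-size family of circuits $g$ with values in $[-1,1]$ satisfies*
$$\liminf\|g-f_i^P\|_P^2\ge c_r.$$

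In particular, no estimator that is computed and evaluated in time polynomial in $|G|$ solves CP on this sequence.

## 5. A computationally efficient strategy

For a polynomial $p$, let $|p|_1$ be the sum of the absolute values of its coefficients.

**Estimation algorithm.**

- *Step 1.* Choose a degree $D$.
- *Step 2.* Minimize $\frac1n\sum_k(X_i^k-p(X^k))^2$, up to an additive error $\varepsilon/4$, over the polynomials $p$ in $(x_j)_{j\neq i}$ with degree at most $D$ and $|p|_1\le2^{D+1}$. Call the result $\hat p_i$.

Step 2 is a convex quadratic program in at most $M^D$ variables. It takes time polynomial in $n$, $M^D$ and $1/\varepsilon$.

**Theorem 5.1.** *Let $\rho\le1$ and $0<\varepsilon<1/2$. There is $D=D(\lambda,\rho,\varepsilon)$, with $D\le C_{\lambda,\rho}\log(1/\varepsilon)$ when $\rho<1$, such that the following holds. If $P\in\mathcal P(\lambda,\rho)$ and $n\ge C\,D\,16^D\varepsilon^{-2}\log(Mn)$, then with probability at least $1-1/n$,*
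$$\|\hat p_i-f_i^P\|_P^2\le\varepsilon\quad\text{for all }i\in V.$$

**Corollary 5.2.** *Assume W($\lambda$) and $\rho(G)\le\rho<1$. This covers the two standard classes when $\kappa<1$. Using $n=(M/\varepsilon)^{O(1)}$ samples and time $M^{O(\log(M/\varepsilon))}$, one can compute a law $\hat P$ such that $\mathrm{TV}(\hat P,P)\le\varepsilon$ with probability at least $1-1/n$. The law $\hat P$ can be evaluated and sampled within the same time. The implied constants depend only on $\lambda$ and $\rho$.*

The next statement, a variant of the parity embeddings in [8, 12, 22], explains the exponent $\log(1/\varepsilon)$.

**Proposition 5.3.** *For every $r>0$ there is $\alpha>0$ with the following property. For every $A\subset V\setminus\{i\}$ with $|A|=k\ge2$, the law $2^{-M}(1+\alpha^{k-1}x_i\prod_{j\in A}x_j)$ belongs to $\mathcal D(r)$.*

**Remark.** Solving CP for this law with $\varepsilon=\alpha^{2k}/4$ detects a noisy parity of $k$ bits. That task is conjectured to need time $M^{\Omega(k)}$. Under this conjecture, the exponent in Theorem 5.1 has the optimal order for every $0<\rho<1$.

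## 6. Discussion

The closest positive results are [12] and [22]. Goel, Klivans and Koehler [12] treat restricted Boltzmann machines, for which $\rho=0$. They write the conditional mean as a two-layer network with the activations used below, and learn it by polynomial regression. We extend this description to every hidden graph, up to the point where estimation becomes impossible. Compared with [22], we obtain total variation instead of transportation distance, a minimax rate for CP, and the exact threshold.

Galves, Orlandi and Takahashi [10] identify interacting pairs from partial observations under Dobrushin's condition, among $O(\log n)$ candidate sites. Mei and Wu [21] unroll approximate inference into networks, also with latent variables. Their bounds keep a variational approximation error, whereas our representation is exact. Two recent papers concern fully observed models: [9] proves low-degree approximation results at high temperature, and [23] proves a computational transition for learning to sample. Theorem 4.2 is unconditional and has no analogue for fully observed models.

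Several of our tools are borrowed.

- The recursion in Lemma 7.1 is Weitz's [28].
- Bounding Rademacher complexities layer by layer is standard for neural networks [3, 14].
- The polynomial approximation combines Barvinok's interpolation method [4] with a complex contraction argument in the spirit of [20].
- Using ordered blocks as logical spins goes back to Sly and to Sly and Sun [25, 26]. Curie–Weiss blocks are used in this way in [23].
- Step 4 in Section 7.5 is the usual universality argument for restricted Boltzmann machines [18], and the encoding of circuits follows [5].

Some questions remain open. We do not know the optimal exponents at $\rho=1$, or the optimal rate for OL. The estimators of Section 3 are not claimed to be efficient, and the algorithm of Section 5 needs a larger power of $1/\varepsilon$ in its sample size. Finally, our lower bounds use couplings of both signs, so they leave open the case of ferromagnets with arbitrary hidden sites at low temperature.

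## 7. Proofs

### 7.1. Proof of Theorem 3.1

We may assume $\lambda\ge1$. For $|\theta|<1$, let
$$\varphi_\theta(t)=\operatorname{artanh}(\theta\tanh t),\qquad\psi_\theta=\varphi_\theta/\theta,\qquad\psi_0=\tanh .$$
Then $|\varphi_\theta|\le\operatorname{artanh}|\theta|$ and
$$\psi_\theta'(t)=\frac1{1+(1-\theta^2)\sinh^2t}.\tag{7.1}$$
So $\psi_\theta$ is odd and 1-Lipschitz on $\mathbb R$.

For a class $\mathcal U$ of functions on $\mathbb R^V$, let $T_a\,\mathcal U$ be the class of finite sums
$$\ell+\sum_k\varphi_{\theta_k}\circ u_k,$$
where $\ell$ is affine, $u_k\in\mathcal U$, and
$$\sum_k|\theta_k|\le a,\qquad|\ell|_1+\sum_k\operatorname{artanh}|\theta_k|\le\lambda .$$
Set $\mathcal U_0=\{0\}$, $\mathcal U_{D+1}=T_\rho\,\mathcal U_D$ and $\mathcal F_D=T_\lambda T_\lambda\,\mathcal U_D$. These classes increase with $D$, and we call their unions $\mathcal U_\infty$ and $\mathcal F$. All of them contain $0$, are closed under negation, and are bounded by $\lambda$ on $\{-1,1\}^V$. All the parameters satisfy $|\theta_k|\le\theta_*:=\tanh\lambda$.

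**Lemma 7.1.** *If $P$ is the observed law of a finite model satisfying W($\lambda$) and B($\rho$), then $\operatorname{artanh}f_i^P\in\mathcal F$.*

*Proof.* For $\Lambda\subset G$ and fields $g\in\mathbb R^\Lambda$, let $Z_\Lambda(g)$ be the partition function on $\Lambda$ with couplings $J$ and fields $g$. Let $U(\Lambda,g,v)$ be the artanh of the mean of $\sigma_v$ in this model. With $e_w$ the coordinate vector at $w$, we have
$$\frac12\log\frac{Z_\Lambda(g+se_w)}{Z_\Lambda(g-se_w)}=\frac12\log\frac{\cosh(U+s)}{\cosh(U-s)}=\varphi_{\tanh s}(U),\qquad U=U(\Lambda,g,w).$$
Let $w_1,\dots,w_m$ be the neighbors of $v$ in $\Lambda$, and write $J_t=J_{vw_t}$ and $\Lambda'=\Lambda\setminus\{v\}$. Separating the two values of $\sigma_v$ gives
$$U(\Lambda,g,v)=g_v+\frac12\log\frac{Z_{\Lambda'}(g+\sum_tJ_te_{w_t})}{Z_{\Lambda'}(g-\sum_tJ_te_{w_t})}.$$
Change the signs one at a time. With $g^t=g+\sum_{s<t}J_se_{w_s}-\sum_{s>t}J_se_{w_s}$, the ratio telescopes, and
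$$U(\Lambda,g,v)=g_v+\sum_{t=1}^m\varphi_{\tanh J_t}\big(U(\Lambda',g^t,w_t)\big).\tag{7.2}$$

Now $\operatorname{artanh}f_i^P(x)=U(H\cup\{i\},g,i)$, where $g_w=h_w+\sum_{j\in V\setminus\{i\}}J_{wj}x_j$. Apply (7.2) repeatedly. The recursion ends, since each step removes a site.

The fields remain affine in $x$. The inequality $|g_w|_1+\sum_{w'\in\Lambda}|J_{ww'}|\le\lambda$ is preserved, because removing $v$ deletes $|J_{wv}|$ from the sum and adds at most $|J_{wv}|$ to $|g_w|_1$. At depth two or more, the current site is hidden and was reached from an adjacent hidden site, which has been removed. There, $\sum_t\tanh|J_t|\le\rho$. At depths zero and one, this sum is at most $\lambda$. ∎

**Lemma 7.2.** *If $\mathcal U$ contains $0$, is closed under negation and is bounded by $\lambda$ on $\{-1,1\}^V$, then*
$$R_n(T_a\,\mathcal U)\le2\lambda\delta_n+a\,\big(R_n(\mathcal U)+3\lambda\delta_n\big).$$

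*Proof.* By (A2), the affine functions with $|\ell|_1\le\lambda$ have complexity at most $\lambda\sqrt{2\log(2M+2)/n}\le2\lambda\delta_n$.

Let $\Psi=\{\psi_\theta\circ u:\ 0\le\theta\le\theta_*,\ u\in\mathcal U\}$. We have $\varphi_\theta\circ u=|\theta|\,\psi_{|\theta|}\circ(\pm u)$ and $0\in\Psi$. So the nonlinear part contributes at most $aR_n(\Psi)$.

The expansion $\psi_\theta(t)=\sum_{m\ge0}\theta^{2m}(\tanh t)^{2m+1}/(2m+1)$ shows that
$$|\psi_\theta(t)-\psi_{\theta'}(t)|\le|\psi_\theta(\lambda)-\psi_{\theta'}(\lambda)|\qquad\text{for }|t|\le\lambda.$$
Since $\psi_\theta(\lambda)\in[0,\lambda]$, there are $n$ values $\theta_1,\dots,\theta_n$ such that every $\psi_\theta$ is within $\lambda/n$ of some $\psi_{\theta_s}$ on $[-\lambda,\lambda]$.

Fix $x^1,\dots,x^n$, and let $Z_s=\sup_{u\in\mathcal U}\frac1n\sum_k\zeta_k\psi_{\theta_s}(u(x^k))$. By (A1), $\mathbb EZ_s\le R_n(\mathcal U)$. Changing one sign changes $Z_s$ by at most $2\lambda/n$. So (A2) gives
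$$R_n(\Psi)\le R_n(\mathcal U)+\lambda\sqrt{2(\log n)/n}+\lambda/n\le R_n(\mathcal U)+3\lambda\delta_n.\qquad∎$$

At $\rho=1$, we also need the strict nonlinearity of $\psi_\theta$.

**Lemma 7.3.** *If $\rho\le1$ and $D\ge1$, every element of $\mathcal F$ is within $CD^{-1/2}$ of $\mathcal F_D$, uniformly on $\{-1,1\}^V$.*

*Proof.* Let $\Delta_D=\sup_{u\in\mathcal U_\infty}\inf_{u'\in\mathcal U_D}\|u-u'\|_\infty$, so that $\Delta_D\le\lambda$. By (7.1), $\psi_\theta'$ is even, decreasing in $|t|$ and increasing in $|\theta|$. Hence
$$|\psi_\theta(t)-\psi_\theta(t')|\le2\psi_{\theta_*}(|t-t'|/2)\qquad\text{for }|\theta|\le\theta_*.$$
Also $\psi'_{\theta_*}(t)\le(1+t^2/\cosh^2\lambda)^{-1}$, so $2\psi_{\theta_*}(\Delta/2)\le\Delta-c\Delta^3$ for $0\le\Delta\le\lambda$.

Given $u=\ell+\sum_k\varphi_{\theta_k}\circ u_k$ in $\mathcal U_\infty$, replace each $u_k$ by an approximation in $\mathcal U_D$. The result lies in $\mathcal U_{D+1}$. Since $\sum_k|\theta_k|\le1$, we obtain $\Delta_{D+1}\le\Delta_D-c\Delta_D^3$. Therefore $\Delta_{D+1}^{-2}\ge\Delta_D^{-2}+2c$, and $\Delta_D\le(2cD)^{-1/2}$. The two top layers multiply this error by at most $\lambda^2$. ∎

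**Conclusion of the proof.** Iterating Lemma 7.2 gives
$$R_n(\mathcal F_D)\le C\delta_n\Big(1+\sum_{k<D}\rho^k\Big).$$
If $\rho<1$, let $D\to\infty$ to get $R_n(\mathcal F)\le C\delta_n/(1-\rho)$.

For every $\rho\le1$, Lemma 7.3 gives $R_n(\mathcal F)\le C(D\delta_n+D^{-1/2})$. If $\delta_n\le1$, the choice $D=\lceil\delta_n^{-2/3}\rceil$ yields $R_n(\mathcal F)\le C\delta_n^{1/3}$. If $\delta_n>1$, this bound follows from $R_n(\mathcal F)\le\lambda$.

By Lemma 7.1, the class in the theorem lies in the closure of $\mathcal F$, which has the same complexity. ∎

### 7.2. Proof of Theorem 3.2

We may assume $\delta_n\le1$, so that $\delta_n\le v_n$. Otherwise $v_n\ge1$, and both bounds follow from the boundedness of the classes.

For $Q\in\mathcal P(\lambda,\rho)$, let $u_i^Q=\operatorname{artanh}f_i^Q$. The loss $(x_i-\tanh u)^2$ is bounded by $4$ and is 4-Lipschitz in $u$. Apply Theorem 3.1, (A1), and (A3) with $t=\log(2Mn)$. With probability at least $1-1/n$, for all $i$,
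$$\sup_Q\big|(P_n-P)(x_i-f_i^Q)^2\big|\le Cv_n .$$
Since $P(x_i-g)^2=\|g-f_i^P\|_P^2+P(x_i-f_i^P)^2$, inequality (3.1) follows.

For (3.2), write $V=\{1,\dots,M\}$. Let $x^{(i)}$ be $x$ with all coordinates beyond $i$ set to $1$. Telescoping gives
$$\log Q(x)-\log Q(1,\dots,1)=\sum_{i=1}^M(x_i-1)\,u_i^Q(x^{(i)}).$$
For each $i$, the summands are bounded by $2\lambda$. As $Q$ varies, they form a class of complexity at most $Cv_n$, by Theorem 3.1 and (A1). Constants vanish under $P_n-P$. So (A3) gives, with probability at least $1-1/n$,
$$\sup_Q|(P_n-P)\log Q|\le CMv_n.$$
Finally, $P_n\log(Q/\hat P)\le0$ for every $Q\in\mathcal P(\lambda,\rho)$. Hence
$$\mathrm{KL}(P\|\hat P)-\mathrm{KL}(P\|Q)=P\log(Q/\hat P)\le(P-P_n)\log(Q/\hat P)\le2CMv_n.\qquad∎$$

### 7.3. Proof of Proposition 3.3

Let $b=\min\{\lambda,1\}$ and $k=\lceil4\sqrt{n/\log M}\rceil$, so that $k\le5\sqrt{n/\log M}$. Choose $k$ disjoint groups of $q=\lfloor(M-1)/k\rfloor$ sites in $V\setminus\{i\}$. For $n_0$ large, $q\ge4M^{1/3}$.

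For a set $A$ with one site in each group, put the coupling $b/k$ between $i$ and each site of $A$. The resulting law and conditional mean are
$$P_A(x)=2^{-M}\prod_{j\in A}\big(1+x_ix_j\tanh(b/k)\big),\qquad f_A(x)=\tanh\Big(\frac bk\sum_{j\in A}x_j\Big).$$
A greedy choice gives at least $q^k/(2^kq^{k/2})\ge M^{k/6}$ such sets, any two of which differ in at least $k/2$ groups. The corresponding functions $f_A$ are at squared distance at least $c/k$ in $L^2$ of the uniform law. They are also at distance at least $c$ in the supremum norm.

The divergence of $P_A$ from the uniform law is at most $k\tanh^2(b/k)\le1/k$. By Fano's inequality, every test between these sets errs with average probability at least
$$1-\frac{n/k+\log2}{(k/6)\log M}\ge\frac12 .$$
So for some $A$, the expected squared error of $\hat f$ under the uniform law is at least $c/k$. Under $P_A$, the density of $(x_j)_{j\ne i}$ with respect to the uniform law is at least $\cosh(b/k)^{-k}\ge e^{-1/2}$. The result follows. ∎

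### 7.4. Proof of Corollary 3.4

We may assume $\delta_n\le1$. Let $\tilde\omega_{ij}$ be defined like $\omega_{ij}$, with $\hat f_i$ in place of $f_i^P$. Since $P(x^{\oplus j})\le e^{2\lambda}P(x)$, inequality (3.1) gives
$$|\tilde\omega_{ij}-\omega_{ij}|\le(1+e^\lambda)\|\hat f_i-f_i^P\|_P\le C\sqrt{v_n}.$$
Conditionally on the first sample, Hoeffding's inequality and a union bound give $|\hat\omega_{ij}^2-\tilde\omega_{ij}^2|\le C\delta_n$ for all $i,j$, with probability at least $1-1/n$. Thus $\max_{i,j}|\hat\omega_{ij}-\omega_{ij}|\le C\sqrt{v_n}$, which implies both inclusions. ∎

### 7.5. Proof of Theorem 4.1

**Step 1. Ordered blocks.** We construct zero-field models $\mu_N$, each with a set $U_N$ of sites called *ports*. Write $m$ for the average spin over $U_N$. We require:

- (a) $|U_N|\to\infty$ and $\liminf_N\mu_N(m^2)>0$.
- (b) For some $b>0$, a disjoint union of copies of $\mu_N$ still satisfies the constraints of $\mathcal C$ after each port receives at most one new coupling, to another port, or one field, of absolute value at most $b$.

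For $\mathcal D(r)$, fix $1<r'<r$ and take the Curie–Weiss model with couplings $r'/N$. All its sites are ports, $b=r-r'$, and (a) follows from (A6).

For $\mathcal B(d,\beta)$, let $\theta=\tanh\beta$. Choose $q\in(0,1)$ such that $p=(1-q)\theta+q\theta^2>1/(d-1)$. Take the $d$-regular graphs of (A5) for this $p$. Subdivide each edge once with probability $q$, independently, and call the new vertices ports. Put the coupling $\beta$ on every edge. Ports have degree two and are not adjacent, so (b) holds with $b=\beta$.

Consider percolation with parameter $\theta$ on the subdivided graph. Call an original edge open if all its pieces are open. Averaged over the subdivision, this is percolation with parameter $p$ on the original graph. Given this configuration, each open edge is subdivided with probability $q\theta^2/p$.

With probability at least $1/2$, some cluster has at least $c_0N-1$ open edges. By Jensen's inequality, the expected number of ordered pairs of connected ports is therefore at least $c_1N^2$, for some $c_1>0$ and all large $N$. Fix a subdivision that achieves this bound. By (A4),
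$$\sum_{u,v\in U_N}\mu_N(\sigma_u\sigma_v)\ge c_1N^2.$$
Since $|U_N|\le dN/2$, property (a) follows.

**Step 2. Making the magnetization two-valued.** Along a subsequence, the law of $m$ under $\mu_N$ converges to a symmetric law $\pi$. By (a), $m_*=\max\operatorname{supp}\pi$ is positive. As $K\to\infty$, the law proportional to $e^{Km^2}\pi(dm)$ concentrates on $\pm m_*$. By a diagonal argument, there is a sequence $K_N=o(\log|U_N|)$ such that $|m|\to m_*$ in probability under
$$\nu_N\propto e^{K_Nm^2}\mu_N.$$

Let $s$ be the sign of $m$, with ties broken by the spin at a fixed site. The average of $\nu_N(\sigma_us)$ over the ports $u$ equals $\nu_N(|m|)$. So, along a further subsequence, we can choose ports $u_N$ such that $\xi=\sigma_{u_N}s$ has mean tending to some $\tau\ge m_*$. Reversing all spins preserves $\xi$ and changes the sign of $s$. Hence $s$ is a fair sign, independent of $\xi$.

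None of these choices depends on $M$ or on the law of $S$.

**Step 3. Simulating an arbitrary Ising model.** Let $\mathcal E$ be a polynomial of degree at most two in $L\ge M$ variables. Take $L$ copies of the block, with variables $m_a,s_a,\xi_a$, and consider the law proportional to
$$e^{\mathcal E(m_1/m_*,\dots,m_L/m_*)}\,\nu_N^{\otimes L}.\tag{7.3}$$
Under $\nu_N^{\otimes L}$, the exponent is bounded and differs from $\mathcal E(s)$ by a term tending to zero in probability. So under (7.3), the vector $(s,\xi)$ converges in law. In the limit, $s$ has law proportional to $e^{\mathcal E}$, and the $\xi_a$ are i.i.d. of mean $\tau$, independent of $s$. We observe the copies of $u_N$ in the first $M$ blocks, whose spins are $s_a\xi_a$.

It remains to approximate (7.3) by a model satisfying the constraints of $\mathcal C$. The law (7.3) is proportional to $e^W\mu_N^{\otimes L}$, where $W$ is a quadratic polynomial in $m_1,\dots,m_L$ with $w:=|W|_1=o(\log|U_N|)$.

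Let $k=\lfloor|U_N|^{1/3}\rfloor$. Replace each monomial $m_am_{a'}$ of $W$ by $\frac1k\sum_{t=1}^k\sigma_{u_t}\sigma_{v_t}$, where $u_t$ and $v_t$ are uniform random ports of blocks $a$ and $a'$. Replace each monomial $m_a$ by $\frac1k\sum_{t=1}^k\sigma_{u_t}$ in the same way. All draws are independent. Call the result $\hat W$.

For each fixed $\sigma$, the variable $\hat W(\sigma)$ has mean $W(\sigma)$ and variance at most $w^2/k$. The probability that some port is drawn twice is $O(k^2/|U_N|)$, which tends to zero. By Markov's inequality, some draw without repetition satisfies
$$\mu_N^{\otimes L}\big(|\hat W-W|\big)\le2w/\sqrt k.$$
Both $|W|$ and $|\hat W|$ are at most $w$. So the laws proportional to $e^{\hat W}\mu_N^{\otimes L}$ and $e^W\mu_N^{\otimes L}$ are at total variation distance at most $2we^{2w}/\sqrt k$, which tends to zero.

The first of these laws is an Ising model in which each port has at most one new coupling or field, of size at most $w/k\to0$. By (b), it satisfies the constraints of $\mathcal C$. This proves the theorem whenever the law of $S$ is a marginal of an unconstrained Ising model.

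**Step 4. Arbitrary laws.** Let $\nu$ be a law on $\{-1,1\}^V$. For each $y$ in its support, add a variable $z_y\in\{0,1\}$. With $d_H$ the Hamming distance and $B>0$, take the quadratic function
$$\mathcal E(s,z)=\sum_yz_y\big(\log(B\nu(y))-B\,d_H(s,y)\big).$$
As $B\to\infty$, the marginal weight of $s$ is
$$\prod_y\big(1+B\nu(y)e^{-Bd_H(s,y)}\big)=(1+B\nu(s))(1+o(1)).$$
So the marginal law of $s$ tends to $\nu$. Since $\mathcal C$ is closed, the theorem follows. ∎

### 7.6. Proof of Theorem 4.2

Let $M'=M-1$ and $K=\lfloor e^{\tau^2M'/16}\rfloor$. For $M$ large, $K\ge16$ and $n\le K/4$. A Hamming ball of radius $M'/4$ contains a fraction at most $e^{-M'/8}$ of $\{-1,1\}^{V\setminus\{i\}}$. So there is a code $\mathcal K$ of $K$ words at mutual distances at least $M'/4$.

Fix a labeling $F:\mathcal K\to\{-1,1\}$. Let $Y$ be uniform on $\mathcal K$, and let $S$ equal $Y$ on $V\setminus\{i\}$ and $F(Y)$ at $i$. By Theorem 4.1, the law $P^F$ of $X=(S_j\xi_j)_j$ belongs to $\mathcal C$. Let $\hat Y$ be a codeword nearest to $(X_j)_{j\ne i}$. By Hoeffding's inequality,
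$$\mathbb P(\hat Y\ne Y)\le Ke^{-\tau^2M'/8}\le1/K.$$

Draw $F$ uniformly at random. Reveal to the statistician the set $\mathcal S$ of codewords behind the $n$ samples, together with their labels. Given this information and the sample, the labels outside $\mathcal S$ are independent fair signs. Let $(Y,X)$ be a fresh draw. Then $\mathbb P(Y\notin\mathcal S)\ge3/4$, so
$$\mathbb E\big(\hat f(X)-\tau F(Y)\big)^2\ge\tfrac34\tau^2 .$$
For fixed $F$, the function $f^F:=f_i^{P^F}$ is the conditional mean of $\tau F(Y)$ given $(X_j)_{j\ne i}$. Comparing it with the predictor $\tau F(\hat Y)$ gives
$$\mathbb E\big(f^F(X)-\tau F(Y)\big)^2\le4\tau^2/K\le\tau^2/4.$$
By orthogonality, the average of $\mathbb E\|\hat f-f^F\|_{P^F}^2$ over $F$ is the difference of these two expectations. It is therefore at least $\tau^2/2$.

For the second bound, let $g(x)=x_i\,F(\hat Y(x))\,\mathbf 1\{\hat Y(x)\notin\mathcal S\}$. Averaging over the unseen labels gives $\mathbb E\,\hat P(g)=0$. On the other hand,
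$$P^F(g)\ge\tau\,(3/4-2/K)\ge\tau/2.$$
Since $|g|\le1$, the average of $\mathbb E\,\mathrm{TV}(\hat P,P^F)$ over $F$ is at least $\tau/4$. ∎

### 7.7. Proof of Theorem 4.3

By [16], the assumption gives a polynomial-time generator $\Gamma:\{0,1\}^\ell\to\{0,1\}^{2\ell}$ whose output on a uniform seed is indistinguishable from uniform by polynomial-size circuits.

Consider a circuit whose uniform input consists of a sign $b$, a seed $z$ and a string $z'$ of length $2\ell$. It sets $Y=\Gamma(z)$ if $b=1$, and $Y=z'$ otherwise. It outputs $b$ and $\ell$ copies of each bit of $Y$. There are $M=2\ell^2+1$ outputs, and $i$ denotes the first one.

**Encoding the circuit.** Take one variable for each of the $L=\operatorname{poly}(\ell)$ wires. In $0/1$ variables, an AND gate with inputs $y,y'$ and output $o$ has penalty $yy'-2(y+y')o+3o$. Copy and NOT gates have penalties $(o-y)^2$ and $(o+y-1)^2$. Each penalty is a nonnegative integer that vanishes exactly when the gate is consistent.

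Let $\mathcal E(s)$ be $-2L$ times the total penalty, written as a multi-affine function of signs. The law proportional to $e^{\mathcal E}$ is within $2^Le^{-2L}$ of the uniform law on consistent computations.

**Reducing the width.** Fix $1<r'<r$, and let $m_*$ be as in (A6). Let $w=L+|\mathcal E(\cdot/m_*)|_1$, which is polynomial in $\ell$. Take $L$ Curie–Weiss blocks with couplings $r'/N$, where $N$ is the least odd integer above $w^8$. Weight their product law by $e^{\mathcal E(m/m_*)}$, where $m=(m_1,\dots,m_L)$ is the vector of block magnetizations. This is an Ising model of width at most $r'+w/N$, which is at most $r$ for large $\ell$. Observe one spin in each output block.

Compare it with the *ideal* law, in which the weight is $e^{\mathcal E(s)}$ and $s_a=\operatorname{sign}m_a$. Let $\Delta=\mathcal E(m/m_*)-\mathcal E(s)$. We always have $|\Delta|\le2w$. Under the ideal law, the $|m_a|$ keep their Curie–Weiss distribution. So by (A6), $|\Delta|\le2wN^{-1/4}=O(1/w)$ outside an event of probability $e^{-\Omega(w^4)}$. The two laws are therefore at total variation distance $o(1)$.

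Under the ideal law, the observed spins are $s_a\xi_a$. The $\xi_a$ are i.i.d., independent of $s$, and their mean tends to $m_*$.

**Conclusion.** Majority votes recover $Y$ from $(X_j)_{j\ne i}$ with probability $1-o(1)$. Testing whether $Y$ is in the range of $\Gamma$ then gives $\hat b$ equal to $b$ with probability $1-o(1)$. Hence
$$\|f_i^P\|_P^2\ge2\,\mathbb E(X_i\,m_*\hat b)-m_*^2=m_*^2-o(1).$$
For a polynomial-size circuit $g$, we have $\mathbb E(X_ig(X))=o(1)$. Otherwise, applying $g$ to noisy copies of a string would distinguish $\Gamma(z)$ from $z'$. Thus
$$\|g-f_i^P\|_P^2\ge\|f_i^P\|_P^2-2\,\mathbb E(X_ig(X))\ge m_*^2-o(1).\qquad∎$$

### 7.8. Proofs of Theorem 5.1 and Corollary 5.2

**Lemma 7.4.** *There is $D$ as in Theorem 5.1 with the following property. For every $P\in\mathcal P(\lambda,\rho)$ and $i\in V$, some polynomial $p$ in $(x_j)_{j\ne i}$ of degree at most $D$ satisfies $|p|_1\le2^{D+1}$ and $|p-f_i^P|\le\varepsilon$ on $\{-1,1\}^V$.*

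*Proof.* Assume $\lambda\ge1$. By Lemma 7.1, it suffices to approximate $\tanh\circ\,u$ within $\varepsilon/2$ for $u\in\mathcal F$. We then set $x_i=1$, which increases neither the degree nor $|p|_1$.

Fix $\eta>0$. Near $z=0$, write $u(zx)=\sum_ku_k(x)z^k$, where $u_k$ is a homogeneous polynomial of degree $k$. Define the *size* of $u$ by
$$s(u)=\max\Big\{\sum_{k\ge1}\eta^k|u_k|_1,\ \ \sup_{x\in\{-1,1\}^V,\ |\operatorname{Im}z|<\eta}|\operatorname{Im}u(zx)|\Big\}.$$
We set $s(u)=\infty$ if some map $z\mapsto u(zx)$ has no holomorphic extension to this strip. The size is subadditive and homogeneous, and $s(\ell)\le\lambda\eta$ for our affine terms. We claim that
$$s(u)\le\tfrac14\quad\Longrightarrow\quad s(\psi_\theta\circ u)\le\frac{s(u)}{1-2s(u)}.\tag{7.4}$$

On the strip $|\operatorname{Im}t|<\pi/4$, we have $|\tanh t|<1$ and $\operatorname{Re}\sinh^2t\ge-\sin^2(\operatorname{Im}t)$. So $\psi_\theta$ is holomorphic there, and (7.1) gives $|\psi_\theta'(t)|\le\cos^{-2}(\operatorname{Im}t)\le2$. Integrating vertically yields $|\operatorname{Im}\psi_\theta(t)|\le\tan|\operatorname{Im}t|$. Since $\tan y\le y/(1-2y)$ on $[0,1/4]$, this controls the second term of the size.

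At a real point, the first Taylor coefficient of $\psi_\theta$ is at most $1$ in absolute value. By Cauchy's estimate, the $m$-th is at most $2(4/\pi)^{m-1}/m\le2^{m-1}$ for $m\ge2$. Expand $\psi_\theta$ around $u(0)$ and use that $|\cdot|_1$ is submultiplicative. The first term of the size is then at most $\sum_{m\ge1}2^{m-1}s(u)^m$. This proves (7.4).

If $\rho<1$, take $b=(1-\rho)/(28\lambda^2)$ and $\eta=(1-\rho)b/(2\lambda)$. Then $\lambda\eta+\rho b/(1-2b)\le b$. By (7.4) and induction, $s\le b$ on $\mathcal U_\infty$. The two top layers raise this bound to $3\lambda b$ and then to $7\lambda^2b\le1/4$.

If $\rho=1$, first use Lemma 7.3 to replace $u$ by an element of $\mathcal F_{D_0}$ within $\varepsilon/4$, where $D_0=O(\varepsilon^{-2})$. Each layer turns a bound $s\le1/4$ into $\lambda\eta+2\lambda s$. So $s(u)\le1/4$ for a small enough $\eta=\eta(\lambda,\varepsilon)$.

In both cases, $f=\tanh\circ\,u$ satisfies $|f(zx)|\le1$ for $|\operatorname{Im}z|<\eta$. By (7.4) with $\theta=0$, its Taylor coefficients satisfy $\sum_{k\ge0}\eta^k|f_k|_1\le2$.

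The function $\Phi(y)=(4\eta/\pi)\operatorname{artanh}y$ maps the unit disk onto this strip, and $\Phi(y_*)=1$ for $y_*=\tanh(\pi/(4\eta))$. Write
$$f(\Phi(y)x)=\sum_kc_k(x)y^k.$$
Since $\Phi(0)=0$, each $c_k$ is a polynomial of degree at most $k$. By Cauchy's estimate, $|c_k|\le1$ on $\{-1,1\}^V$. So $p=\sum_{k\le D}c_ky_*^k$ is within $y_*^{D+1}/(1-y_*)$ of $f$. This is at most $\varepsilon/4$ for some $D\le C_\eta\log(1/\varepsilon)$.

Finally, $\Phi$ has nonnegative Taylor coefficients, and $\Phi(1/2)\le\eta$. Hence
$$\sum_k2^{-k}|c_k|_1\le\sum_k\eta^k|f_k|_1\le2,$$
and $|p|_1\le2^{D+1}$. ∎

**Proof of Theorem 5.1.** Let $B=2^{D+1}$. By (A2), the polynomials of Step 2 have complexity at most $B\sqrt{2\log(2M^D)/n}$. On this class, the squared loss is $2(B+1)$-Lipschitz and bounded by $(B+1)^2$. By (A1) and (A3), with probability at least $1-1/(Mn)$, its uniform deviation is at most $CB^2\sqrt D\,\delta_n$. Under the hypothesis on $n$, this is at most $\varepsilon/8$. Lemma 7.4 then gives
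$$\|\hat p_i-f_i^P\|_P^2\le\varepsilon^2+\varepsilon/4+\varepsilon/4\le\varepsilon.$$
A union bound over $i$ ends the proof. ∎

**Proof of Corollary 5.2.** Write $V=\{1,\dots,M\}$, and let $g_i=\mathbb E[X_i\mid X_1,\dots,X_{i-1}]$. Declare the sites $i+1,\dots,M$ hidden. Since $\rho(A)\le\rho(G)$ for all $A\subset G$, assumption B($\rho$) still holds. So the preceding proof estimates all the $g_i$ with squared error at most $\varepsilon^2/(M\cosh^2\lambda)$, with probability at least $1-1/n$.

Clip the estimates to $[-\tanh\lambda,\tanh\lambda]$, which does not increase the error, and call them $\hat g_i$. Let $\hat P(x)=\prod_i(1+x_i\hat g_i(x))/2$. The chain rule and the bound $\mathrm{KL}\le\chi^2$ give
$$\mathrm{KL}(P\|\hat P)\le\cosh^2\lambda\,\sum_i\|\hat g_i-g_i\|_P^2\le\varepsilon^2 .$$
Pinsker's inequality concludes the proof. ∎

### 7.9. Proof of Proposition 5.3

Let $a=r/26$. Attach to three spins a hidden site with field $a$ and couplings $a$. Summing over this site adds $\log\cosh(a(1+\sigma_1+\sigma_2+\sigma_3))$ to the exponent, up to a constant. In the multi-affine expansion of this function, the coefficient of $\sigma_1\sigma_2\sigma_3$ is
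$$\gamma=\tfrac18\big(\log\cosh4a-4\log\cosh2a\big)<0.$$
The other coefficients are at most $4a$ in absolute value. Reverse the sign of one of the three couplings, and cancel the terms of degree one and two by direct fields and couplings. This creates a weight proportional to $1+\alpha\sigma_1\sigma_2\sigma_3$, with $\alpha=\tanh|\gamma|$. It uses width at most $13a$ at each site.

Write $A=\{j_1,\dots,j_k\}$. Set $y_1=x_{j_1}$ and $y_k=x_i$, and let $y_2,\dots,y_{k-1}$ be new hidden spins. Apply the construction to the triples $(y_{t-1},x_{j_t},y_t)$ for $2\le t\le k$. Each site lies in at most two triples, so the width is at most $r$. When $\prod_{t=2}^k(1+\alpha y_{t-1}x_{j_t}y_t)$ is summed over the hidden spins, only the constant term and the full product survive. This gives the stated law. ∎

## 8. Appendix

We recall the classical results used above.

**(A1) Contraction** [24, Lemma 26.9]. If $\chi_1,\dots,\chi_n$ are $L$-Lipschitz and $\mathcal A\subset\mathbb R^n$ is bounded, then
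$$\mathbb E\sup_{a\in\mathcal A}\sum_k\zeta_k\chi_k(a_k)\le L\,\mathbb E\sup_{a\in\mathcal A}\sum_k\zeta_ka_k.$$

**(A2) Maximal inequality** [6, Sections 2.5 and 6.1]. Let $Z_1,\dots,Z_N$ be functions of $n$ independent variables. Suppose that each changes by at most $2B/n$ when one variable changes. Then
$$\mathbb E\max_sZ_s\le\max_s\mathbb EZ_s+B\sqrt{2(\log N)/n}.$$

**(A3) Uniform deviations** [24, Section 26.1]. If the functions in $\mathcal G$ are bounded by $B$, then with probability at least $1-2e^{-t}$,
$$\sup_{g\in\mathcal G}|(P_n-P)g|\le2R_n(\mathcal G)+B\sqrt{2t/n}.$$

**(A4) Comparison with percolation** [15, Theorems 1.16 and 3.21]. Consider the zero-field Ising model with coupling $\beta>0$ on every edge of a finite graph. The mean of $\sigma_u\sigma_v$ is at least the probability that $u$ and $v$ are connected in bond percolation with parameter $\tanh\beta$.

**(A5) Giant component** [1, 13]. Let $d\ge3$ and $p>1/(d-1)$. There are $c_0>0$ and simple $d$-regular graphs on $N\to\infty$ vertices on which bond percolation with parameter $p$ has a cluster of at least $c_0N$ vertices with probability at least $1/2$.

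**(A6) Curie–Weiss model.** Let $r'>1$, and let $m_*$ be the positive solution of $m=\tanh(r'm)$. Consider $N$ spins with all couplings equal to $r'/N$ and no field. Their average $m$ satisfies $\big||m|-m_*\big|\le N^{-1/4}$ outside an event of probability $e^{-\Omega(\sqrt N)}$. This follows from Stirling's formula, because the rate function of $m$ has exactly two global minima, at $\pm m_*$, and both are nondegenerate.

## References

1. N. Alon, I. Benjamini and A. Stacey. Percolation on finite graphs and isoperimetric inequalities. *Ann. Probab.* 32, 2004.
2. A. Anandkumar and R. Valluvan. Learning loopy graphical models with latent variables: efficient methods and guarantees. *Ann. Statist.* 41, 2013.
3. P. Bartlett and S. Mendelson. Rademacher and Gaussian complexities: risk bounds and structural results. *J. Mach. Learn. Res.* 3, 2002.
4. A. Barvinok. *Combinatorics and Complexity of Partition Functions.* Springer, 2016.
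5. A. Bogdanov, E. Mossel and S. Vadhan. The complexity of distinguishing Markov random fields. *RANDOM*, 2008.
6. S. Boucheron, G. Lugosi and P. Massart. *Concentration Inequalities.* Oxford University Press, 2013.
7. G. Bresler. Efficiently learning Ising models on arbitrary graphs. *STOC*, 2015.
8. G. Bresler, F. Koehler, A. Moitra and E. Mossel. Learning restricted Boltzmann machines via influence maximization. arXiv:1805.10262.
9. G. Chandrasekaran, J. Gaitonde, A. Moitra and A. Vasilyan. Low-degree learning from localization schemes. arXiv:2604.06109.
10. A. Galves, E. Orlandi and D. Y. Takahashi. Identifying interacting pairs of sites in Ising models on a countable set. arXiv:1006.0272.
11. H.-O. Georgii. *Gibbs Measures and Phase Transitions.* De Gruyter, 1988.
12. S. Goel, A. Klivans and F. Koehler. From Boltzmann machines to neural networks and back again. *NeurIPS*, 2020.
13. A. Goerdt. The giant component threshold for random regular graphs with edge faults. *Theoret. Comput. Sci.* 259, 2001.
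14. N. Golowich, A. Rakhlin and O. Shamir. Size-independent sample complexity of neural networks. *COLT*, 2018.
15. G. Grimmett. *The Random-Cluster Model.* Springer, 2006.
16. J. Håstad, R. Impagliazzo, L. Levin and M. Luby. A pseudorandom generator from any one-way function. *SIAM J. Comput.* 28, 1999.
17. A. Klivans and R. Meka. Learning graphical models using multiplicative weights. *FOCS*, 2017.
18. N. Le Roux and Y. Bengio. Representational power of restricted Boltzmann machines and deep belief networks. *Neural Comput.* 20, 2008.
19. M. Lerasle and D. Y. Takahashi. An oracle approach for interaction neighborhood estimation in random fields. arXiv:1010.4783.
20. J. Liu, A. Sinclair and P. Srivastava. Fisher zeros and correlation decay in the Ising model. *J. Math. Phys.* 60, 2019.
21. S. Mei and Y. Wu. Deep networks as denoising algorithms: sample-efficient learning of diffusion models in high-dimensional graphical models. arXiv:2309.11420.
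22. A. Moitra, E. Mossel and C. Sandon. Learning to sample from censored Markov random fields. *COLT*, 2021.
23. A. Risteski and T.-D. Vuong. A computational phase transition for learning-to-sample from Ising models. arXiv:2605.24752.
24. S. Shalev-Shwartz and S. Ben-David. *Understanding Machine Learning.* Cambridge University Press, 2014.
25. A. Sly. Computational transition at the uniqueness threshold. *FOCS*, 2010.
26. A. Sly and N. Sun. Counting in two-spin models on $d$-regular graphs. *Ann. Probab.* 42, 2014.
27. M. Vuffray, S. Misra, A. Lokhov and M. Chertkov. Interaction screening: efficient and sample-optimal learning of Ising models. *NeurIPS*, 2016.
28. D. Weitz. Counting independent sets up to the tree threshold. *STOC*, 2006.
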